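\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A metric Thom--Milnor bound and exact definable choices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semialgebraic set splits into finitely many pieces on which its inner distance is comparable to the Euclidean one. We determine the order of the number of pieces needed. For a subset of $\R^n$ described by $s$ polynomials of degree $d$, it suffices to take $O((sd)^n)$ pieces, with a comparison constant that depends only on $n$. This is the order of the Thom--Milnor bound for connected components, and it is optimal. The pieces are semialgebraic and lie on Lipschitz graphs of arbitrarily small slope. We deduce exact definable choices with the same number of pieces, a structure theorem for the almost-critical values of polynomial maps, a B\'ezout theorem for Lipschitz graphs, and Euclidean embeddings of the inner metric with distortion logarithmic in the degree.
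\end{abstract}

\maketitle

\section{Introduction}

This paper gives an optimal quantitative form of the decomposition of a semialgebraic set into metrically simple pieces. We start by describing the problem and what is known about it.

We say that $S\subset\R^n$ has \emph{total degree at most $D$}, where $D\geq 1$, if it is a Boolean combination of sets $\{p_i>0\}$ and $\{p_i=0\}$, for polynomials satisfying
\[
\deg p_1+\dots+\deg p_s\leq D .
\]
For $s$ polynomials of degree at most $d$ one can take $D=sd$. The \emph{inner distance} $d_S(x,y)\in[0,\infty]$ is the infimum of the lengths of the paths in $S$ from $x$ to $y$.

Two basic theorems concern this distance. The first is the Thom--Milnor bound \cite{Mil,Thom,BPR}: the set $S$ splits into at most $C(n)D^n$ parts on which $d_S$ is finite. The second is due to Kurdyka \cite{Kur}; see also \cite{Par,KO,KP}. It says that $S$ splits into finitely many semialgebraic parts on which $d_S(x,y)\leq L(n)|x-y|$, and it underlies much of the Lipschitz geometry of tame sets.

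The proofs of the second theorem use successive projections. As with cylindrical decomposition, counting the parts in such a construction gives a power of $D$ whose exponent grows exponentially with $n$. We know of no better bound in the literature. Our main result is that the count of the first theorem holds for the second.

\begin{theoremintro}[Metric Thom--Milnor bound]\label{thm:A}
For every $n$ there is $L=L(n)$, and for every $\epsilon\in(0,1]$ there is $C=C(n,\epsilon)$, with the following property. Every semialgebraic set $S\subset\R^n$ of dimension $k$ and total degree at most $D$ has a partition into at most
\[
C\,D^n
\]
semialgebraic sets $X$, each of which satisfies:
\begin{enumerate}[(i)]
\item $d_S(x,y)\leq L\,|x-y|$ for all $x,y\in X$;
\item $X$ lies on the graph of an $\epsilon$--Lipschitz map $V\to V^\perp$, for some linear subspace $V\subset\R^n$ of dimension $k$.
\end{enumerate}
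\end{theoremintro}

The set $S$ need not be smooth, closed or bounded, and the constants do not depend on the coefficients of the polynomials. By (i), each piece lies in one connected component of $S$, so the order $D^n$ is optimal. By (i) again, every function that is $1$--Lipschitz for $d_S$ is $L$--Lipschitz in the Euclidean sense on each piece.

\begin{remark}[Scope of the statement]
The short paths in (i) run in $S$. Unlike Kurdyka's cells, our pieces need not contain these paths, and they may be disconnected. We bound the number of pieces, but obtain no useful bound for the degrees needed to describe them. We do not track the dependence of $L$ and $C$ on $n$.
\end{remark}

The closest quantitative results that we know are the bounds on geodesic diameters in \cite[Ch.~4]{YC} and \cite{DK}, and the theorem of Binyamini and Novikov \cite{BN} that polynomially many Yomdin--Gromov charts suffice. These estimates are made at one fixed scale. The charts are not bi-Lipschitz, so they do not give (i), which concerns all scales at once.

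Our starting point was the problem of definable choice. Given a compact set $S$ and a linear projection $\mathrm{pr}:\R^n\to\R^\ell$, one looks for a semialgebraic subset of $S$ with one point in each nonempty fiber and with controlled geometry. Lerario, Rizzi and Tiberio \cite{LRT} constructed \emph{approximate} choices, in the Hausdorff sense, whose degree is linear in that of $S$. A bound on the degree does not pass to Hausdorff limits. The conclusions of Theorem~\ref{thm:A} do, and this gives exact choices.

\begin{theoremintro}[Quantitative exact definable choice]\label{thm:B}
Let $S\subset\R^n$ be compact, of total degree at most $D$. Let $\mathrm{pr}:\R^n\to\R^\ell$ be a linear surjection and let $\epsilon\in(0,1]$. There is a semialgebraic set $A\subset S$ such that:
\begin{enumerate}[(i)]
\item $\mathrm{pr}$ maps $A$ bijectively onto $\mathrm{pr}(S)$;
\item $A$ is the union of at most $C(n,\epsilon)D^n$ semialgebraic sets, each lying on an $\epsilon$--Lipschitz graph of dimension $\ell$;
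\item $d_S(x,y)\leq L(n)|x-y|$ on each of these sets.
\end{enumerate}
\end{theoremintro}

\subsection{Approximations and matchings}
The proof is an induction on the dimension in which degrees grow only by a constant factor at each step. We first replace $S$ by a smooth complete intersection of degree $O(D)$. This use of Hausdorff approximation follows \cite{BR,BL,LRT}. We then cut the smooth set into a bounded number of almost flat manifolds with boundary $Y$, each immersed in $\R^k$.

The difficulty is that $Y$ may have many sheets lying very close to one another. These must go into different pieces. Numbering the sheets would cost a power of $D$ at each step of the induction, and this is what has to be avoided.

Around each point of $Y$ we grow a cube until it touches the boundary. The contact points lie on polar sets of $\partial Y$, which by induction split into $O(D^n)$ pieces. We call these pieces \emph{anchors}. The area formula shows that any $j$ overlapping sheets of comparable size touch at least $j/K$ anchors, where $K$ does not depend on $D$. By Hall's marriage theorem, the anchors themselves can then be used to tell the sheets apart. This is Lemma~\ref{lem:hall}, the main new step. A gluing argument makes the resulting partition semialgebraic.

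\subsection{Applications}
Quantitative definable choices were designed for Yomdin's version of Sard's theorem \cite{Yom,YC,LRT-Sard}, which bounds the covering numbers of almost-critical values. Our next result describes the shape of these values. We write $\sigma_1\geq\sigma_2\geq\cdots$ for singular values.

\begin{theoremintro}[Structure of almost-critical values]\label{thm:C}
Let $F:\R^n\to\R^m$ be a polynomial map of degree at most $d$, where $d\geq1$. Let $0\leq k<m$, $\lambda\geq0$, $\rho>0$ and $\epsilon\in(0,1]$. There are at most $C(n,m,\epsilon)\,d^n$ graphs in $\R^m$, all $\epsilon$--Lipschitz and of dimension $k$, such that
\[
F\big(\{x\in\R^n \mid |x|\leq\rho,\ \sigma_{k+1}(D_xF)\leq\lambda\}\big)
\]
lies within distance $C(n,m)\lambda\rho$ of their union.
\end{theoremintro}

No bound on $\sigma_1,\dots,\sigma_k$ is assumed. Covering the graphs by balls gives an entropy estimate of Yomdin's type. For $\lambda=0$ and $k=m-1$, the critical values on a ball lie on $O(d^n)$ Lipschitz hypersurfaces, with an exponent independent of $m$. Since $n$ is fixed, we make no claim about the infinite-dimensional Sard problem behind \cite{LRT}; see \cite{LRT-counter} for recent progress on it.

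Next, B\'ezout's theorem has an analogue in which only one of the two intersecting objects is algebraic.

\begin{corollaryintro}[B\'ezout theorem for Lipschitz graphs]\label{cor:D}
Let $Z\subset\R^n$ be the common zero set of polynomials $f_1,\dots,f_j$ of degree at most $d$, and let $\alpha\in(0,1]$. Let $E\subset Z$ be a set of points at which $df_1,\dots,df_j$ are independent. Assume that
\[
\dist(y-x,T_xZ)\geq\alpha|y-x|\qquad\text{for all }x,y\in E.
\]
Then $\#E\leq C(n,\alpha)\,d^n$.
\end{corollaryintro}

For example, consider any curve that is a $1$--Lipschitz graph over the vertical axis. It meets a hypersurface of degree $d$ in at most $C(n)d^n$ regular points where the tangent hyperplane has slope at most $1/2$. This order is attained, see Remark~\ref{rem:sharpD}.

Finally, Birbrair and Mostowski \cite{BM} proved that a compact connected semialgebraic set, with its inner metric, has a bi-Lipschitz embedding in a Euclidean space. Theorem~\ref{thm:A} and Bourgain's method \cite{Bou} give the optimal order of the distortion. We do not require the embedding to be semialgebraic.

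\begin{corollaryintro}[Embedding the inner metric]\label{cor:E}
If $S\subset\R^n$ is connected and has total degree at most $D$, where $D\geq2$, then $(S,d_S)$ embeds in a Euclidean space with distortion at most $C(n)\log D$. For $n\geq3$ this order cannot be improved.
\end{corollaryintro}

\section{Approximations and limits in semialgebraic geometry}

\subsection{Inner distances and pieces}
For Theorem~\ref{thm:C} we need to measure lengths on the graph of a polynomial map. Fix $n\geq1$, $m\geq0$ and a polynomial map $F:\R^n\to\R^m$ of degree at most $D$. Put
\[
M:=n+m,\qquad \Phi(x):=(x,F(x))\in\R^M .
\]
In this section and the next, the \emph{length} of a path $\gamma$ in $\R^n$ is the Euclidean length of $\Phi\circ\gamma$, and $d_S$ is defined with this length. For a linear subspace $V$, the orthogonal projections onto $V$ and $V^\perp$ are denoted by $\Pi_V$ and $\Pi_V^\perp$.

\begin{definition}[Pieces]
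A set $X\subset S$ is an \emph{$(L,k,\epsilon)$--piece of $S$} if there is a $k$--dimensional subspace $V\subset\R^M$ such that, for all $x,y\in X$,
\[
d_S(x,y)\leq L|\Phi(x)-\Phi(y)|,\qquad
|\Pi_V^\perp(\Phi(x)-\Phi(y))|\leq\epsilon\,|\Pi_V(\Phi(x)-\Phi(y))| .
\]
\end{definition}

Subsets of pieces are pieces, so a cover by pieces gives a partition. We call a number \emph{controlled} if it is bounded by some function of $n,m,\epsilon,D$ alone. A semialgebraic set is controlled if its total degree is. These functions are never estimated. We need them only to take limits.

\begin{theorem}\label{thm:main}
There are $1=L_0\leq L_1\leq\dots\leq L_n$, depending only on $n$ and $m$, such that the following holds for $0\leq k\leq n$ and $\epsilon\in(0,1]$. Every $S\subset\R^n$ of total degree at most $D$ and dimension at most $k$ has a partition into at most $C(n,m,\epsilon)D^n$ controlled $(L_k,k,\epsilon)$--pieces.
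\end{theorem}

Theorem~\ref{thm:A} follows from the case $m=0$ and Kirszbraun's extension theorem.

\subsection{Some classical results}\label{sec:classical}
We use three facts.
\begin{enumerate}[(a)]
\item \emph{Quantifier elimination} \cite{BCR,BPR}. A set defined from controlled sets by a first-order formula of controlled length is controlled.
\item \emph{Semialgebraic triviality} \cite[Thm.~9.3.2]{BCR}. For a semialgebraic family $(S_t)$, it implies that the relation ``$x$ and $y$ lie in the same connected component of $S_t$'' is semialgebraic in $(x,y,t)$.
\item \emph{Kurdyka's theorem with parameters} \cite{Kur}, \cite[\S1]{KP}. There is $L_*=L_*(M)\geq1$ such that every semialgebraic subset of $\R^M\times\R^p$ has a finite semialgebraic partition with the following property. For each part $X$ and each $t\in\R^p$, any two points $a,b$ of the fiber $X_t$ are joined in $X_t$ by a path of Euclidean length at most $L_*|a-b|$.
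\end{enumerate}
The sets of a given total degree form finitely many semialgebraic families, with the coefficients as parameters. Hence (b) and (c), applied to controlled sets, produce a controlled number of controlled sets. The number of parts in (c) will not enter our final count.

\subsection{Smooth approximations}
We write $\mathcal U_\eta(S)$ for the Euclidean $\eta$--neighbourhood of $S$.

\begin{definition}[Models]
A \emph{model} of dimension $k$ is a set $Z=U\cap\{f=0\}$, where:
\begin{enumerate}[(i)]
\item $U\subset\R^n$ is open and bounded, of total degree at most $6D$, and some polynomial $P$ of degree at most $6D$ vanishes on $\partial U$ and nowhere on $U$;
\item $f:\R^n\to\R^{n-k}$ is polynomial of degree at most $12D$, and $0$ is a regular value of $f$.
\end{enumerate}
For $k=n$ this means $Z=U$.
\end{definition}

The next lemma is a simple version of the critical point constructions in \cite{BR,BL,LRT}.

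\begin{lemma}\label{lem:model}
Let $S$ have total degree at most $D$, let $A\subset S$ be finite and nonempty, and let $\mathrm{pr}:\R^n\to\R^k$ be a linear surjection. There is a compact set $S'$ with $A\subset S'\subset S$ such that the following holds. For every $\eta>0$ there is a model $Z=U\cap\{f=0\}$ of dimension $k$ with $A\subset U\subset\mathcal U_\eta(S')$. Moreover, for each $a\in A$, the set $Z$ meets the connected component of $a$ in $U\cap\mathrm{pr}^{-1}(\mathrm{pr}(a))$.
\end{lemma}

\begin{proof}
Let $p_1,\dots,p_s$ describe $S$, and let $\Sigma\subset\{0,\pm1\}^s$ be the set of their sign vectors at points of $A$. Take $r>\max_{a\in A}|a|$, and take $t>0$ smaller than every nonzero $|p_i(a)|$. For $0<\tau<t$ put
\begin{align*}
S'&:=\bigcup_{\sigma\in\Sigma}\{|x|\leq r,\ \ p_i=0\text{ if }\sigma_i=0,\ \ \sigma_ip_i\geq t\text{ if }\sigma_i\neq0\},\\
U&:=\bigcup_{\sigma\in\Sigma}\{|x|<r,\ \ |p_i|<\tau\text{ if }\sigma_i=0,\ \ \sigma_ip_i>t\text{ if }\sigma_i\neq0\},\\
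P&:=(|x|^2-r^2)\prod_i(p_i^2-\tau^2)(p_i^2-t^2).
\end{align*}
Then $A\subset S'\subset S$ and $A\subset U$, and the pair $U,P$ satisfies (i). By compactness, $U\subset\mathcal U_\eta(S')$ for small $\tau$. This proves the lemma when $k=n$.

For $k<n$, choose linear coordinates $(u,v)$ with $u=\mathrm{pr}(x)$. Set $f:=\nabla_v(P^2)-\lambda$, where $\lambda$ is a small regular value of $\nabla_v(P^2):\R^n\to\R^{n-k}$. The component $G$ of $a$ in the statement is bounded and open in its fiber. The polynomial $P$ vanishes on its relative boundary, and $P(a)\neq0$. For small $\lambda$, the maximum of $P^2-\lambda\cdot v$ on $\overline G$ is therefore attained in $G$. At that point $f=0$.
\end{proof}

\subsection{Passing to the limit}
The following lemma is a known elementary case of the definability of types \cite{MS}. Given an ultrafilter, ``for most $\alpha$'' means for a set of indices that belongs to it.

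\begin{lemma}\label{lem:limit}
Let $(X_\alpha)$ be subsets of $\R^n$ of total degree at most $E$, and fix an ultrafilter on the index set. Then $\{x\mid x\in X_\alpha\text{ for most }\alpha\}$ is semialgebraic, with total degree bounded in terms of $n$ and $E$.
\end{lemma}

\begin{proof}
For most $\alpha$ the same Boolean combination is used. So it suffices to describe the limiting sign of a family $p_\alpha$ in a finite-dimensional space $\mathcal P$ of polynomials. We claim that there are $q_1,\dots,q_r\in\mathcal P$, with $r\leq\dim\mathcal P$, with the following property. For every $x$, the sign of $p_\alpha(x)$ is, for most $\alpha$, the sign of the first nonzero $q_i(x)$, or zero if there is none.

If $p_\alpha=0$ for most $\alpha$, take $r=0$. Otherwise fix a scalar product on $\mathcal P$, and let $q_1$ be the limit of $p_\alpha/\|p_\alpha\|$ along the ultrafilter. Where $q_1(x)\neq0$ it gives the right sign. Where $q_1(x)=0$, the value $p_\alpha(x)$ does not change if we project $p_\alpha$ onto $q_1^\perp$. The claim follows by induction on $\dim\mathcal P$.
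\end{proof}

\begin{proposition}[Reduction to models]\label{prop:reduction}
Assume that every finite subset of every model $Z$ of dimension $k$ is covered by $N$ controlled $(L,k,\epsilon)$--pieces of $Z$. Then every $S$ of total degree at most $D$ and dimension at most $k$ is covered by $N$ controlled $(L,k,\epsilon)$--pieces of $S$.
\end{proposition}

\begin{proof}
By Noether normalization, applied to the Zariski closure of $S$, some linear surjection $\mathrm{pr}:\R^n\to\R^k$ has finite fibers on $S$. Fix a finite nonempty set $A\subset S$. Lemma~\ref{lem:model} with $\eta=1/j$ gives models $Z_j$. For $a\in A$, let $a_j\in Z_j$ be a point of the component described in that lemma. This component contains $a$ and, for large $j$, lies in any given neighbourhood of the finite set $S'\cap\mathrm{pr}^{-1}(\mathrm{pr}(a))$. Hence $a_j\to a$.

Cover $\{a_j\mid a\in A\}$ by controlled pieces $X_{j,1},\dots,X_{j,N}$ of $Z_j$, and put
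\[
\Omega_{j,i}:=\{x\in\R^n\mid \dist(x,X_{j,i})\leq\dist(x,X_{j,i'})\text{ for all }i'\}.
\]
For each $j$, these sets are controlled and cover $\R^n$. Pass to a subsequence along which each $A\cap\Omega_{j,i}$ is constant and the subspaces attached to the pieces converge.

Let $a,b\in A\cap\Omega_{j,i}$. Both are limits of points of $X_{j,i}$ as $j\to\infty$. These points are joined in $\mathcal U_{1/j}(S')$ by paths of length at most $L|\Phi(a)-\Phi(b)|+o(1)$. By the Arzel\`a--Ascoli theorem, $a$ and $b$ are joined in $S'\subset S$ by a path of length at most $L|\Phi(a)-\Phi(b)|$. The second inequality in the definition of a piece also passes to the limit.

Thus for every finite $A\subset S$ we have a cover of $\R^n$ by controlled sets $\Omega_{A,1},\dots,\Omega_{A,N}$ whose traces on $A$ are $(L,k,\epsilon)$--pieces of $S$. Take an ultrafilter on the family of these sets $A$ such that each $x\in S$ belongs to most $A$. Define
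\[
X_i:=\{x\in S\mid x\in\Omega_{A,i}\text{ for most }A\}.
\]
The sets $X_i$ cover $S$, and they are controlled by Lemma~\ref{lem:limit}. Any two points of $X_i$ belong to $A\cap\Omega_{A,i}$ for most $A$. So $X_i$ is a piece, its subspace being the limit along the ultrafilter of the corresponding subspaces.
\end{proof}

\section{Quantitative Lipschitz decompositions}

We prove Theorem~\ref{thm:main} by induction on $k$, verifying the hypothesis of Proposition~\ref{prop:reduction}. A model of dimension $0$ has at most $(12D)^n$ points by B\'ezout's theorem. This settles the case $k=0$.

Let now $k\geq1$, and assume the theorem in all smaller dimensions and for all degrees. Set
\[
L':=\max\{L_{k-1},L_*\},\qquad \kappa:=3\sqrt k,\qquad \Gamma:=64\kappa .
\]
We also use a parameter $0<\theta\leq1/(2L')$, which is fixed at the end. A constant is called \emph{structural} if it depends only on $n,m,k$. In particular it does not depend on $D$, $\epsilon$ or $\theta$. The constants in $O(\cdot)$ are structural.

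\subsection{Preliminary constructions}
Let $Z=U\cap\{f=0\}$ be a model of dimension $k$, and let $A\subset Z$ be finite.

\begin{construction}[Almost flat manifolds]\label{con:flat}
For a $k$--dimensional subspace $V\subset\R^M$ with an orthonormal basis, let $\pi_V:\R^n\to\R^k$ give the coordinates of $\Pi_V\Phi$. Define polynomials of degree $O(D)$ by
\[
J_V:=\det D(f,\pi_V),\qquad h_V:=J_V^2-(1-\theta^2)\sum_{V'}J_{V'}^2,
\]
where $V'$ runs over the coordinate $k$--planes of $\R^M$.

For $x\in Z$ put $T:=D_x\Phi(T_xZ)$. Then $J_V(x)^2$ is $\det(\Pi_V|_T)^2$ times a positive factor independent of $V$. By the Cauchy--Binet formula, $h_V(x)>0$ if and only if $\det(\Pi_V|_T)^2>1-\theta^2$. The singular values of $\Pi_V|_T$ are at most $1$, so this implies
\begin{equation}\label{eq:tangent}
|\Pi_V^\perp w|\leq\theta|w|\qquad\text{for all }w\in T .
\end{equation}
By compactness of the Grassmannian, there is a finite set $\mathcal V$, depending only on $M,k,\theta$, such that the sets $\{h_V>0\}$ with $V\in\mathcal V$ cover $Z$.

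For $V\in\mathcal V$, let $\tau>0$ be a small regular value of $(Ph_V)^2$ on $Z$, and put
\[
g:=(Ph_V)^2-\tau,\qquad Y:=Z\cap\{h_V>0,\ g\geq0\}.
\]
Then $Y$ is a compact $k$--manifold of total degree $O(D)$, with boundary $\partial Y=Y\cap\{g=0\}$. For small $\tau$, its interior $Y^\circ$ contains $A\cap\{h_V>0\}$.
\end{construction}

It remains to partition each $Y^\circ$. We fix $V$ and write $\pi:=\pi_V$. By \eqref{eq:tangent}, the map $\pi$ is a local diffeomorphism near $Y$ in $Z$, and a path in $Y$ is at most twice as long as its image under $\pi$. Integrating \eqref{eq:tangent} along paths in a subset $Y'\subset Y$ gives
\begin{equation}\label{eq:flat}
|\Pi_V^\perp(\Phi(x)-\Phi(y))|\leq\theta\,d_{Y'}(x,y)\qquad\text{for }x,y\in Y'.
\end{equation}
Since $\theta L'\leq1/2$, it follows that
\begin{equation}\label{eq:absorb}
d_{Y'}(x,y)\leq L'|\Phi(x)-\Phi(y)|\quad\Longrightarrow\quad d_{Y'}(x,y)\leq2L'|\pi(x)-\pi(y)| .
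\end{equation}

\begin{construction}[Polar sets and anchors]
For $p\in\partial Y$, let $\nu(p)\in S^{k-1}$ be the outer unit normal of $Y$ in the local coordinates $\pi$. By Cramer's rule, $\partial g/\partial\pi_j=G_j/J_V$, where $G_j$ is the determinant $J_V$ with $\pi_j$ replaced by $g$. So $\nu$ is the direction of the polynomial vector $-J_V\cdot(G_1,\dots,G_k)$, which has degree $O(D)$. For a nonempty $I\subset\{1,\dots,k\}$ put
\[
W_I:=\{p\in\partial Y\mid \nu_j(p)=0\text{ for all }j\notin I\}.
\]
The pairs $(p,Q)\in\partial Y\times\mathrm O(k)$ with $Q\nu(p)\in\R^I$ form a semialgebraic set of codimension $k-\#I$. Hence, after a generic rotation of the basis of $V$, we have
\[
\dim W_I\leq\#I-1\qquad\text{for every }I .
\]
This rotation does not change $Y$.

Let $\vartheta:=1/(16\kappa L')$. For $\omega$ in a fixed finite $\vartheta$--net of $S^{k-1}$, put $W_{I,\omega}:=W_I\cap\{|\nu-\omega|\leq\vartheta\}$. This set has total degree $O(D)$ and dimension less than $k$. By induction it splits into $O(D^n)$ controlled $(L',\#I-1,1)$--pieces. We call the nonempty ones the \emph{anchors of type $(I,\omega)$}. Let $\mathcal B$ be the collection of the anchors of all types, so that
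\begin{equation}\label{eq:number}
\#\mathcal B=O(D^n).
\end{equation}
\end{construction}

Along a path in $\partial Y$, the velocity of the projected path is orthogonal to $\nu$. So for $p,q\in W_{I,\omega}$ we have $|\omega\cdot(\pi(p)-\pi(q))|\leq\vartheta\,d_{W_{I,\omega}}(p,q)$. Together with \eqref{eq:absorb}, this shows that two points $p,q$ of one anchor of type $(I,\omega)$ satisfy
\begin{equation}\label{eq:anchor}
d_Y(p,q)\leq2L'|\pi(p)-\pi(q)|,\qquad
|\omega\cdot(\pi(p)-\pi(q))|\leq\frac{|\pi(p)-\pi(q)|}{8\kappa}.
\end{equation}

\subsection{Maximal cubes and their contacts}
For $x\in Y$ and $w\in\R^k$, the segment from $\pi(x)$ to $\pi(x)+w$ has at most one continuous lift to $Y$ starting at $x$. When the lift exists, we denote its endpoint by $x\oplus w$. Then
\[
(x\oplus w)\oplus(-w)=x,\qquad d_Y(x,x\oplus w)\leq2|w| .
\]
We say that $x$ and $y$ are \emph{aligned} if $y=x\oplus(\pi(y)-\pi(x))$. Each connected component of the preimage in $Y$ of a segment is mapped injectively by $\pi$. So $x$ and $y$ are aligned exactly when they lie in one component of $Y\cap\pi^{-1}([\pi(x),\pi(y)])$. By Section~\ref{sec:classical}, the graph of $\oplus$ is controlled.

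Let $x\in Y^\circ$. The vectors $w$ whose lift exists and stays in $Y^\circ$ form a bounded open set. On it, $w\mapsto x\oplus w$ is the exponential map of the flat metric pulled back by $\pi$. Let $R(x)>0$ be the largest number such that this set contains the open cube $\{|w|_\infty<R(x)\}$.

The map $w\mapsto x\oplus w$ is Lipschitz on this cube. Since $Y$ is compact, it is defined and continuous on the closed cube. Uniqueness of lifts gives
\begin{align}
(x\oplus w)\oplus(w'-w)&=x\oplus w' &&\text{if }|w|_\infty,|w'|_\infty\leq R(x),\label{eq:compose}\\
|R(x\oplus w)-R(x)|&\leq|w|_\infty &&\text{if }|w|_\infty<R(x).\label{eq:lipR}
\end{align}

By maximality of $R(x)$, there is $w$ with $|w|_\infty=R(x)$ and $p:=x\oplus w\in\partial Y$. Any such $p$ is called a \emph{contact} of $x$. In the coordinates $\pi$ near $p$, the function $g$ is nonnegative on the closed cube and vanishes at $\pi(p)$. Hence $w$ maximizes the scalar product with $\nu(p)$ on the cube $\{|w|_\infty\leq R(x)\}$. That is,
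\begin{equation}\label{eq:contact}
\nu(p)\cdot w=R(x)|\nu(p)|_1,\qquad p\in W_I\ \text{ for }\ I=\{j\mid |w_j|=R(x)\}.
\end{equation}

We say that an anchor $B$ is \emph{adjacent} to $x\in Y^\circ$ if it contains a contact of some point $x\oplus w$ with $|w|_\infty\leq R(x)/4$. We also put
\[
r_B(x):=\dist(\pi(x),\pi(B)),
\]
so that $|r_B(x)-r_B(y)|\leq|\pi(x)-\pi(y)|$. The next lemma says that an adjacent anchor and the point $\pi(x)$ determine $R(x)$ up to a constant factor.

\begin{lemma}\label{lem:scale}
If $B$ is adjacent to $x$, then some $p\in B$ satisfies $d_Y(x,p)\leq\kappa R(x)$, and
\[
r_B(x)/\kappa\leq R(x)\leq8\,r_B(x).
\]
\end{lemma}

\begin{proof}
Write $R=R(x)$. Let $p=x'\oplus w'\in B$ be a contact of $x'=x\oplus w$, where $|w|_\infty\leq R/4$. By \eqref{eq:lipR} we have $3R/4\leq R(x')\leq5R/4$. Therefore
\[
|\pi(p)-\pi(x)|\leq d_Y(x,p)\leq2(|w|+|w'|)\leq\kappa R .
\]
This proves the first assertion and the lower bound for $R$. By \eqref{eq:contact},
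\[
\nu(p)\cdot(\pi(p)-\pi(x))\geq\big(R(x')-|w|_\infty\big)|\nu(p)|_1\geq R/2 .
\]
Let $(I,\omega)$ be the type of $B$. Take any $q\in B$ and put $\delta:=|\pi(q)-\pi(x)|$. Replacing $\nu(p)$ by $\omega$ and using \eqref{eq:anchor}, we get
\[
\frac R2\leq\vartheta\kappa R+\omega\cdot(\pi(p)-\pi(q))+\delta
\leq\frac R{16}+\frac{\kappa R+\delta}{8\kappa}+\delta\leq\frac R4+2\delta .
\]
Hence $R\leq8\delta$.
\end{proof}

\subsection{Matching sheets with anchors}

\begin{lemma}\label{lem:hall}
There is a structural integer $K$ with the following property. For $u\in\R^k$ and $r>0$, let
\[
E(u,r):=\{z\in Y^\circ\mid \pi(z)=u,\ r/\Gamma\leq R(z)\leq\Gamma r\}.
\]
There is an injective map $\mu:E(u,r)\to\mathcal B\times\{1,\dots,K\}$ such that, for each $z$, the anchor in $\mu(z)$ contains a contact of some point $z\oplus w$ with $|w|_\infty\leq r/(8\Gamma)$.
\end{lemma}

\begin{proof}
The set $E(u,r)$ is finite, because $Y$ is compact and $\pi$ is locally injective on it. Say that an anchor \emph{serves} $z$ if it contains a contact as in the statement. Let $E'\subset E(u,r)$, and let $\mathcal B'$ be the set of anchors that serve some point of $E'$. By Hall's marriage theorem, it suffices to prove that $\#E'\leq K\,\#\mathcal B'$.

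Let $B$ be an anchor of type $(I,\omega)$, and put $i:=\#I-1$. Consider
\[
B_u:=\{p\in B\mid |\pi(p)-u|_\infty\leq3\Gamma r\}.
\]
By \eqref{eq:anchor}, the set $\Phi(B_u)$ has diameter $O(r)$. It is also a $1$--Lipschitz graph over a subset of an $i$--plane. So there are a semialgebraic set $\Omega\subset\R^i$ of diameter $O(r)$ and a bijection $\psi:\Omega\to B_u$ such that $\pi\circ\psi$ is $\sqrt2$--Lipschitz. For $\sigma\in\{\pm1\}^I$ define
\begin{gather*}
\Psi_{B,\sigma}:\Omega\times[0,2\Gamma r]\times[-2\Gamma r,2\Gamma r]^{I^c}\to\R^k,\\
\Psi_{B,\sigma}(b,t,v):=\pi(\psi(b))-u-t\sigma-v .
\end{gather*}
Here $\R^I$ and $\R^{I^c}$ are seen as coordinate subspaces of $\R^k$. The domain lies in a Euclidean space of dimension $i+1+(k-i-1)=k$ and has volume $O(r^k)$. The Lipschitz constant is structural. By the area formula \cite[3.2.3]{Fed},
\begin{equation}\label{eq:area}
\int_{\R^k}\#\Psi_{B,\sigma}^{-1}(w)\,dw=O(r^k).
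\end{equation}

Now fix $w$ with $|w|_\infty\leq r/(8\Gamma)$. For each $z\in E'$, choose a contact $p=(z\oplus w)\oplus w'$ of $z\oplus w$. Put $t:=R(z\oplus w)$, which is at most $2\Gamma r$ by \eqref{eq:lipR}. Let $I=\{j\mid|w'_j|=t\}$, and write $w'=t\sigma+v$ with $\sigma\in\{\pm1\}^I$ and $v\in\R^{I^c}$. By \eqref{eq:contact}, the point $p$ lies in an anchor $B$ of type $(I,\omega)$ for some $\omega$. This anchor belongs to $\mathcal B'$. Moreover $p\in B_u$, and
\[
\Psi_{B,\sigma}(\psi^{-1}(p),t,v)=w .
\]
These data determine $z$, since $z=(p\oplus(-w'))\oplus(-w)$. Therefore
\[
\#E'\leq\sum_{B\in\mathcal B'}\sum_\sigma\#\Psi_{B,\sigma}^{-1}(w).
\]
Integrating over the cube $\{|w|_\infty\leq r/(8\Gamma)\}$ and using \eqref{eq:area} gives $\#E'=O(\#\mathcal B')$.
\end{proof}

\subsection{Gluing the matchings}
The matchings at different places and scales are unrelated. We now combine them into one semialgebraic partition.

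\begin{proposition}\label{prop:glue}
There are a structural constant $\eta\in(0,1)$ and a partition of $Y^\circ$ into $O(D^n)$ controlled sets $X$ with the following property. For each $X$ there is an anchor $B$ adjacent to every point of $X$, and any $x,y\in X$ with
\begin{equation}\label{eq:close}
|\pi(x)-\pi(y)|\leq\eta\min\{r_B(x),r_B(y)\}
\end{equation}
are aligned.
\end{proposition}

\begin{proof}
\emph{Step 1: labels.} Apply Kurdyka's theorem to $\Phi(Y^\circ)$. It gives a semialgebraic labelling $a:Y^\circ\to\mathcal A$, where $\mathcal A$ is a finite set of controlled size. By \eqref{eq:absorb}, points with the same label satisfy $d_{Y^\circ}(x,y)\leq2L'|\pi(x)-\pi(y)|$. A path from $x$ of length less than $R(x)$ projects into the open cube of radius $R(x)$ about $\pi(x)$. By uniqueness of lifts, its endpoint is aligned with $x$. Hence
\begin{equation}\label{eq:label}
a(x)=a(y),\quad|\pi(x)-\pi(y)|<\frac{R(x)}{2L'}\quad\Longrightarrow\quad x,y\text{ are aligned}.
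\end{equation}

\emph{Step 2: local plans.} Let $c:=1/(8L'\Gamma)$. For $z\in Y^\circ$ put
\[
\mathcal R(z):=\Big\{x\in Y^\circ\ \Big|\ |\pi(x)-\pi(z)|\leq2cR(z),\ \ \frac2\Gamma\leq\frac{R(x)}{R(z)}\leq\frac\Gamma2\Big\}.
\]
A map $\phi:\mathcal A\to\mathcal B\times\{1,\dots,K\}$ is a \emph{plan for $z$} if, for all $x,y\in\mathcal R(z)$:
\begin{enumerate}[(P1)]
\item the anchor in $\phi(a(x))$ is adjacent to $x$;
\item if $\phi(a(x))=\phi(a(y))$, then $x$ and $y$ are aligned.
\end{enumerate}

We show that every $z$ has a plan. For $x,y\in\mathcal R(z)$ we have
\[
|\pi(x)-\pi(z)|\leq\frac{R(x)}{8L'},\qquad|\pi(x)-\pi(y)|\leq\frac{R(x)}{4L'} .
\]
So $\hat x:=x\oplus(\pi(z)-\pi(x))$ is defined, and it belongs to $E(\pi(z),R(z))$ by \eqref{eq:lipR}. By \eqref{eq:compose}, the points $x$ and $y$ are aligned if and only if $\hat x=\hat y$. By \eqref{eq:label}, the point $\hat x$ therefore depends only on $a(x)$.

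Let $\mu$ be the map of Lemma~\ref{lem:hall} for $E(\pi(z),R(z))$. Set $\phi(a(x)):=\mu(\hat x)$ for $x\in\mathcal R(z)$, and define $\phi$ arbitrarily on the other labels. Property (P2) holds because $\mu$ is injective. The anchor in $\mu(\hat x)$ contains a contact of a point $\hat x\oplus w$ with $|w|_\infty\leq R(z)/(8\Gamma)\leq R(x)/16$. By \eqref{eq:compose}, this point is $x\oplus w'$ with $|w'|_\infty\leq R(x)/4$. This proves (P1).

\emph{Step 3: choosing among the plans.} List all maps $\mathcal A\to\mathcal B\times\{1,\dots,K\}$ as $\phi_1,\dots,\phi_T$. The number $T$ is controlled. Say that $x$ is \emph{near} $z$ if
\[
|\pi(x)-\pi(z)|\leq cR(z),\qquad R(z)/2\leq R(x)\leq2R(z).
\]
This implies $x\in\mathcal R(z)$. Define sets $N_1,\dots,N_T$ recursively: $N_t$ consists of the points for which $\phi_t$ is a plan and which are near no point of $N_1\cup\dots\cup N_{t-1}$.

Every point of $Y^\circ$ has a plan and is near itself. So every $x\in Y^\circ$ is near a point of some $N_t$. Let $t(x)$ be the least such index, and let $z_x\in N_{t(x)}$ be any point that $x$ is near. The sets
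\[
X_{B,j}:=\{x\in Y^\circ\mid\phi_{t(x)}(a(x))=(B,j)\}
\]
partition $Y^\circ$. By (P1), the anchor $B$ is adjacent to every point of $X_{B,j}$.

Fix $(B,j)$. Write $r:=r_B$ and $c':=c/(2\kappa)$. By Lemma~\ref{lem:scale},
\begin{equation}\label{eq:zx}
r(x)/(2\kappa)\leq R(z_x)\leq16\,r(x)\qquad\text{for }x\in X_{B,j}.
\end{equation}
For $x\in X_{B,j}$, let $\mathcal N(x)$ be the set of $y\in X_{B,j}$ with $|\pi(y)-\pi(x)|\leq c'r(x)$. Such points satisfy $r(x)/2\leq r(y)\leq3r(x)/2$. We claim the following.
\begin{enumerate}[(N1)]
\item If $y\in\mathcal N(x)$ and $t(y)=t(x)$, then $x$ and $y$ are aligned.
\item The function $t$ takes at most $J$ values on $\mathcal N(x)$, where $J$ is structural.
\end{enumerate}

To prove (N1), note that Lemma~\ref{lem:scale} gives $r(x)/(2\kappa)\leq R(y)\leq12r(x)$. By \eqref{eq:zx},
\[
\frac1{32\kappa}\leq\frac{R(y)}{R(z_x)}\leq24\kappa,\qquad
|\pi(y)-\pi(z_x)|\leq c'r(x)+cR(z_x)\leq2cR(z_x).
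\]
Since $\Gamma=64\kappa$, both $x$ and $y$ lie in $\mathcal R(z_x)$. Now (P2) applies.

To prove (N2), note that for $y\in\mathcal N(x)$ the pair $(\pi(z_y),R(z_y))$ lies in
\[
\{u\in\R^k\mid|u-\pi(x)|\leq r(x)\}\times\big[r(x)/(4\kappa),\,24r(x)\big].
\]
Cover this region by $J$ sets of diameter at most $c\,r(x)/(4\kappa)$. By scaling, $J$ is structural. Two points whose pairs lie in one of these sets are near each other, so they cannot belong to different sets $N_t$. This proves (N2).

\emph{Step 4: separating the plans.} Put $\eta:=c'/(2J)$. For $x\in X_{B,j}$ and $0\leq i\leq J$, let
\[
\mathcal T_i(x):=\{t(y)\mid y\in X_{B,j},\ |\pi(y)-\pi(x)|\leq2i\eta\,r(x)\}.
\]
These sets contain $t(x)$, increase with $i$, and have at most $J$ elements by (N2). So there is a least $i(x)<J$ with $\mathcal T_{i(x)}(x)=\mathcal T_{i(x)+1}(x)$. Let $e(x)$ be the position of $t(x)$ in the increasing enumeration of $\mathcal T_{i(x)}(x)$. Split $X_{B,j}$ according to the pair $(i(x),e(x))$. By \eqref{eq:number}, the total number of parts is at most $KJ^2\,\#\mathcal B=O(D^n)$.

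Let $x,y$ lie in one part and satisfy \eqref{eq:close}. Write $i=i(x)=i(y)$. Since $r(x)\leq(1+\eta)r(y)$ and $2i\eta\leq1$, we have
\[
2i\eta\,r(x)+|\pi(x)-\pi(y)|\leq2(i+1)\eta\,r(y).
\]
Hence $\mathcal T_i(x)\subset\mathcal T_{i+1}(y)=\mathcal T_i(y)$. By symmetry $\mathcal T_i(x)=\mathcal T_i(y)$. As $e(x)=e(y)$, we get $t(x)=t(y)$. By (N1), the points $x$ and $y$ are aligned.

Finally, all the sets above are defined from $Y$, $\pi$, $\oplus$, the anchors and the labels by first-order formulas of controlled length. The points $z_x$ are not used in these definitions. So all parts are controlled.
\end{proof}

\subsection{Completion of the induction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eta$ be the constant of Proposition~\ref{prop:glue}, and put $L_k:=74\kappa L'/\eta$. This number does not depend on $\theta$, so we may now fix $\theta:=\epsilon/L_k\leq1/(2L')$.

Let $X$ be a part of the partition in Proposition~\ref{prop:glue}, with anchor $B$. Let $x,y\in X$ and $\Delta:=|\pi(x)-\pi(y)|$. We claim that
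\begin{equation}\label{eq:goal}
d_Y(x,y)\leq L_k\Delta .
\end{equation}
If \eqref{eq:close} holds, then $x$ and $y$ are aligned and $d_Y(x,y)\leq2\Delta$. Otherwise $r_B(x)+r_B(y)\leq3\Delta/\eta$. By Lemma~\ref{lem:scale} there are $p,q\in B$ with
\[
d_Y(x,p)+d_Y(y,q)\leq\kappa\big(R(x)+R(y)\big)\leq24\kappa\Delta/\eta .
\]
In particular $|\pi(p)-\pi(q)|\leq\Delta+24\kappa\Delta/\eta$. By \eqref{eq:anchor},
\[
d_Y(x,y)\leq\frac{24\kappa\Delta}\eta+2L'\Big(\Delta+\frac{24\kappa\Delta}\eta\Big)\leq L_k\Delta .
\]
This proves \eqref{eq:goal}.

We have $d_Z\leq d_Y$ and $\Delta=|\Pi_V(\Phi(x)-\Phi(y))|$. So \eqref{eq:goal} and \eqref{eq:flat} show that $X$ is an $(L_k,k,\epsilon)$--piece of $Z$. Letting $V$ range over $\mathcal V$, we cover the finite set $A$ by at most $C(n,m,\epsilon)D^n$ controlled pieces. Proposition~\ref{prop:reduction} completes the induction.
\end{proof}

\section{Definable choices and other applications}

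In this section $L$ denotes the constant $L_n$ of Theorem~\ref{thm:main}. Except in Section~\ref{sec:sard}, we take $m=0$.

\subsection{Exact definable choices}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $S$ is nonempty. Let $A_j\subset S$ be finite and $1/j$--dense. Lemma~\ref{lem:model}, applied with the given projection, yields models $Z_j\subset\mathcal U_{1/j}(S)$ of dimension $\ell$ with $\mathrm{pr}(Z_j)\supset\mathrm{pr}(A_j)$. They play the role of the approximate choices of \cite{LRT}, and their total degree is $O(D)$. By Theorem~\ref{thm:main}, the set $Z_j$ is the union of controlled $(L,\ell,\epsilon)$--pieces $X_{j,1},\dots,X_{j,N}$, with $N\leq C(n,\epsilon)D^n$. Repeating pieces if necessary, we take them nonempty and $N$ independent of $j$.

Pass to a subsequence such that each $\overline{X_{j,i}}$ converges in the Hausdorff metric to a compact set $X_i\subset S$, and such that the attached subspaces converge. As in the proof of Proposition~\ref{prop:reduction}, each $X_i$ is an $(L,\ell,\epsilon)$--piece of $S$. By compactness, $\mathrm{pr}(\bigcup_iX_i)=\mathrm{pr}(S)$.

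The limits $X_i$ are semialgebraic by a theorem of Br\"ocker \cite{Bro}. This also follows from Lemma~\ref{lem:limit}, applied to the sets $\{(x,r)\mid\dist(x,X_{j,i})<r\}$ and a free ultrafilter. Indeed, $x\in X_i$ exactly when $(x,r)$ lies in the limit set for every $r>0$.

Let $A$ consist of the lexicographically least point of each nonempty fiber of $\mathrm{pr}$ on $\bigcup_iX_i$. Then $A$ and the sets $A\cap X_i$ have the required properties.
\end{proof}

\subsection{Almost-critical values}\label{sec:sard}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume first that $\lambda>0$, and put $\theta:=\epsilon/(4\sqrt2L)$. Choose a finite set $\mathcal V$ of $k$--dimensional subspaces of $\R^m$ that is $\theta$--dense for the operator norm distance between orthogonal projections.

If $\sigma_{k+1}(D_xF)\leq\lambda$, then $\|\Pi_{V'}^\perp D_xF\|\leq\lambda$ for some $k$--dimensional subspace $V'$. Hence some $V\in\mathcal V$ satisfies
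\begin{equation}\label{eq:psd}
|\Pi_V^\perp D_xF(v)|^2\leq2\big(\lambda^2|v|^2+\theta^2|D_xF(v)|^2\big)\qquad\text{for all }v\in\R^n .
\end{equation}
Let $S_V$ be the set of points $x$ with $|x|\leq\rho$ that satisfy \eqref{eq:psd}. A quadratic form is nonnegative exactly when its principal minors are, so $S_V$ has total degree $O(d)$.

Apply Theorem~\ref{thm:main} to $S_V$ with $\Phi(x)=(x,\theta F(x)/\lambda)$. Inequality \eqref{eq:psd} reads $|\Pi_V^\perp D_xF(v)|\leq\sqrt2\lambda|D_x\Phi(v)|$. Let $X$ be one of the $O(d^n)$ pieces, and let $y,y'\in F(X)$. Integrating along paths in $S_V$, we get
\[
|\Pi_V^\perp(y-y')|\leq\sqrt2L\big(2\lambda\rho+\theta|y-y'|\big).
\]
By the choice of $\theta$, this implies
\[
|\Pi_V^\perp(y-y')|\leq b+\frac\epsilon2|\Pi_V(y-y')|,\qquad b:=4L\lambda\rho .
\]

Take a maximal subset of $F(X)$ whose projections to $V$ are $2b/\epsilon$--separated. It is the graph of an $\epsilon$--Lipschitz map, which we extend to all of $V$. Every $y\in F(X)$ satisfies $|\Pi_V(y-y')|\leq2b/\epsilon$ for some $y'$ in this subset, and then $|\Pi_V^\perp(y-y')|\leq2b$. So $y$ is within distance $4b$ of the graph. This proves the theorem for $\lambda>0$.

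For $\lambda=0$, apply the result with $\lambda=1/j$. The graphs are bounded in number, are taken over subspaces in $\mathcal V$, and meet the compact set $F(\{|x|\leq\rho\})$. Along a subsequence they converge locally uniformly, and the limit graphs have the required property.
\end{proof}

\subsection{Transverse intersections}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Put $k:=n-j$. For $k=0$ the statement is B\'ezout's theorem, so let $k\geq1$. Set $\theta:=\alpha/(2L+2)$, and define $h_V$ and $\mathcal V$ as in Construction~\ref{con:flat}, with $f=(f_1,\dots,f_j)$. The sets $Z\cap\{h_V>0\}$, for $V\in\mathcal V$, consist of regular points, cover $E$, and have total degree $O(d)$. Split each of them by Theorem~\ref{thm:A}.

Let $x\neq y$ lie in one piece. By \eqref{eq:tangent} we have $|\Pi_V^\perp(y-x)|\leq\theta L|y-x|$. Since $V$ and $T_xZ$ have the same dimension, \eqref{eq:tangent} also gives $\dist(v,T_xZ)\leq\theta|v|$ for $v\in V$. Hence
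\[
\dist(y-x,T_xZ)\leq\theta(L+1)|y-x|<\alpha|y-x| .
\]
So each piece contains at most one point of $E$.
\end{proof}

\begin{remark}[Sharpness for hypersurfaces]\label{rem:sharpD}
Let $n\geq2$ and $q:=\lfloor d/2\rfloor$. The polynomial $p=\sum_{i=1}^n\prod_{a=1}^q(x_i-a)^2$ has $q^n$ real zeros. After a linear change of variables, all chords between them make an angle less than $\pi/8$ with the vertical axis. For a small regular value $\tau>0$, the hypersurface $\{p=\tau\}$ has a small compact component near each zero. At a highest point of such a component the tangent hyperplane is horizontal. These $q^n$ points lie on a $1$--Lipschitz graph over the vertical axis.
\end{remark}

\subsection{Euclidean embeddings}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
We run Bourgain's argument \cite{Bou} with pieces in place of points. Let $X_1,\dots,X_N$ be the nonempty pieces given by Theorem~\ref{thm:A}. Put $\delta_i(x):=d_S(x,X_i)$ and $q:=\lceil\log_2N\rceil+1$. For $1\leq j\leq q$, let $I_j$ be a random set containing each index independently with probability $2^{-j}$. Set $\varphi_j:=\min_{i\in I_j}\delta_i$, with $\varphi_j=0$ if $I_j$ is empty. The formula
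\[
2\,|\iota(x)-\iota(y)|^2=|x-y|^2+\frac1q\sum_{j=1}^q\mathbb E\,|\varphi_j(x)-\varphi_j(y)|^2
\]
describes a map $\iota$ from $S$ to a Euclidean space, which is $1$--Lipschitz for $d_S$.

Let $\Delta:=d_S(x,y)$. If $|x-y|\geq\Delta/(2L)$, the first term gives the required lower bound. Otherwise put $t:=\Delta/(8L)$. The sets $\{i\mid\delta_i(x)\leq t\}$ and $\{i\mid\delta_i(y)\leq t\}$ are disjoint, because a common index would give $\Delta\leq2t+L(|x-y|+2t)<\Delta$.

Let $r_j$ be the least $r\in[0,t]$ such that both $\{i\mid\delta_i(x)\leq r\}$ and $\{i\mid\delta_i(y)\leq r\}$ have at least $2^j$ elements. If there is no such $r$, put $r_j=t$. Then $r_0=0$ and $r_q=t$.

Suppose that $r_{j-1}<r_j$. After exchanging $x$ and $y$ if necessary, the set $\{i\mid\delta_i(x)<r_j\}$ has fewer than $2^j$ elements. The set $\{i\mid\delta_i(y)\leq r_{j-1}\}$ has at least $2^{j-1}$ elements. With probability at least $\frac14(1-e^{-1/2})>\frac1{11}$, the set $I_j$ misses the first and meets the second. In that case $|\varphi_j(x)-\varphi_j(y)|\geq r_j-r_{j-1}$. Summing over $j$ and using the Cauchy--Schwarz inequality, we get
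\[
2\,|\iota(x)-\iota(y)|^2\geq\frac{t^2}{11q^2}.
\]
So the distortion is $O(Lq)=O(\log D)$.

For the lower bound, take a cubic expander graph with $v$ vertices. Place the vertices in a small ball in $\R^3$. Draw each edge as a pair of segments of total length between $1$ and $2$, in general position. The union has total degree $O(v)$, and its inner distance on the vertices is within a factor $2$ of the graph distance. By \cite{LLR}, every Euclidean embedding of it has distortion at least a constant times $\log v$.
\end{proof}

\begin{thebibliography}{LRT24b}

\bibitem[BCR98]{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real Algebraic Geometry}.
\newblock Springer, 1998.

\bibitem[BL23]{BL}
S.~Basu and A.~Lerario.
\newblock Hausdorff approximations and volume of tubes of singular algebraic sets.
\newblock {\em Math. Ann.}, 387:79--109, 2023.

\bibitem[BM00]{BM}
L.~Birbrair and T.~Mostowski.
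\newblock Normal embeddings of semialgebraic sets.
\newblock {\em Michigan Math. J.}, 47:125--132, 2000.

\bibitem[BN19]{BN}
G.~Binyamini and D.~Novikov.
\newblock Complex cellular structures.
\newblock {\em Ann. of Math. (2)}, 190:145--248, 2019.

\bibitem[Bou85]{Bou}
J.~Bourgain.
\newblock On Lipschitz embedding of finite metric spaces in Hilbert space.
\newblock {\em Israel J. Math.}, 52:46--52, 1985.

\bibitem[BPR06]{BPR}
S.~Basu, R.~Pollack, and M.-F. Roy.
\newblock {\em Algorithms in Real Algebraic Geometry}.
\newblock Springer, second edition, 2006.

\bibitem[BR14]{BR}
S.~Basu and M.-F. Roy.
\newblock Divide and conquer roadmap for algebraic sets.
\newblock {\em Discrete Comput. Geom.}, 52:278--343, 2014.

\bibitem[Br\"o92]{Bro}
L.~Br\"ocker.
\newblock Families of semialgebraic sets and limits.
\newblock In {\em Real Algebraic Geometry (Rennes, 1991)}, Lecture Notes in Math. 1524, pages 145--162. Springer, 1992.

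\bibitem[DK06]{DK}
D.~D'Acunto and K.~Kurdyka.
\newblock Bounds for gradient trajectories and geodesic diameter of real algebraic sets.
\newblock {\em Bull. London Math. Soc.}, 38:951--965, 2006.

\bibitem[Fed69]{Fed}
H.~Federer.
\newblock {\em Geometric Measure Theory}.
\newblock Springer, 1969.

\bibitem[KO97]{KO}
K.~Kurdyka and P.~Orro.
\newblock Distance g\'eod\'esique sur un sous-analytique.
\newblock {\em Rev. Mat. Univ. Complut. Madrid}, 10:173--182, 1997.

\bibitem[KP06]{KP}
K.~Kurdyka and A.~Parusi\'nski.
\newblock Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture.
\newblock In {\em Singularity Theory and its Applications}, Adv. Stud. Pure Math. 43, pages 137--177. Math. Soc. Japan, 2006.

\bibitem[Kur92]{Kur}
K.~Kurdyka.
\newblock On a subanalytic stratification satisfying a Whitney property with exponent 1.
\newblock In {\em Real Algebraic Geometry (Rennes, 1991)}, Lecture Notes in Math. 1524, pages 316--322. Springer, 1992.

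\bibitem[LLR95]{LLR}
N.~Linial, E.~London, and Y.~Rabinovich.
\newblock The geometry of graphs and some of its algorithmic applications.
\newblock {\em Combinatorica}, 15:215--245, 1995.

\bibitem[LRT24a]{LRT}
A.~Lerario, L.~Rizzi, and D.~Tiberio.
\newblock Quantitative approximate definable choices.
\newblock arXiv:2409.14869, 2024.

\bibitem[LRT24b]{LRT-Sard}
A.~Lerario, L.~Rizzi, and D.~Tiberio.
\newblock Sard properties for polynomial maps in infinite dimension.
\newblock arXiv:2407.02296, 2024.

\bibitem[LRT26]{LRT-counter}
A.~Lerario, L.~Rizzi, and D.~Tiberio.
\newblock A sub-Riemannian endpoint map with no regular values.
\newblock arXiv:2609.05991, 2026.

\bibitem[Mil64]{Mil}
J.~Milnor.
\newblock On the Betti numbers of real varieties.
\newblock {\em Proc. Amer. Math. Soc.}, 15:275--280, 1964.

\bibitem[MS94]{MS}
D.~Marker and C.~Steinhorn.
\newblock Definable types in o-minimal theories.
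\newblock {\em J. Symbolic Logic}, 59:185--198, 1994.

\bibitem[Par94]{Par}
A.~Parusi\'nski.
\newblock Lipschitz stratification of subanalytic sets.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 27:661--696, 1994.

\bibitem[Tho65]{Thom}
R.~Thom.
\newblock Sur l'homologie des vari\'et\'es alg\'ebriques r\'eelles.
\newblock In {\em Differential and Combinatorial Topology}, pages 255--265. Princeton Univ. Press, 1965.

\bibitem[YC04]{YC}
Y.~Yomdin and G.~Comte.
\newblock {\em Tame Geometry with Application in Smooth Analysis}.
\newblock Lecture Notes in Math. 1834. Springer, 2004.

\bibitem[Yom83]{Yom}
Y.~Yomdin.
\newblock The geometry of critical and near-critical values of differentiable mappings.
\newblock {\em Math. Ann.}, 264:495--515, 1983.

\end{thebibliography}

\end{document}
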